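\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\cU}{\mathcal U}\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}\newcommand{\gH}{\mathfrak H}
\newcommand{\la}{\lambda}\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}\newcommand{\pa}{\partial}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\osc}{osc}

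\begin{document}

\title[Global inverse problem for the good Boussinesq equation]
{Global inverse problem and action-angle variables for the good Boussinesq equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the periodic inverse problem for the third order Lax operator of the good Boussinesq equation on the class $\cU$ of all coefficients in $H^1\oplus L^2$ whose three-point Dirichlet spectrum is real and simple for every shift. No smallness is assumed. The Riemann surfaces that occur are exactly those given by an equilibrium problem for charges on parallel lines in the plane of the quasimomentum, and the charges are the actions. Every finite-energy sequence of actions occurs, precisely when the mean value of the first coefficient lies below a critical value. We obtain a homeomorphism of $\cU$ onto the corresponding open subset of a Hilbert space, and it linearizes the flow.
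\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}
The good Boussinesq equation on the circle $\T=\R/\Z$,
\begin{equation}\label{gbe}
p_t=q_x,\qquad q_t=-\tfrac13p_{xxx}-\tfrac83pp_x,
\end{equation}
is the Lax equation $L_t=[\pa^2+\frac43p,L]$ for the non-self-adjoint operator $L=\pa^3+p\pa+\pa p+q$. The Floquet multipliers of $L$ define a three-sheeted Riemann surface, which does not change in time. The zeros of the Floquet solution at a point $s$ form a divisor on this surface. The divisor projects into the spectrum of the three-point problem
\begin{equation}\label{3p}
Ly=\la y,\qquad y(s)=y(s+1)=y(s+2)=0.
\end{equation}
The inverse problem asks which surfaces and divisors occur, and whether they determine $p$ and $q$.

For the Hill operator the answer is complete. Marchenko and Ostrovskii \cite{MO75} parametrized the spectra by conformal maps onto slit domains, Korotyaev \cite{K99} parametrized them by gap lengths, and global action-angle variables for the KdV equation are constructed in \cite{KP03}.

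For $L$ the answer has been known only near $p=q=0$. McKean \cite{McK81} treated small smooth coefficients. Badanin and Korotyaev estimated the divisor for small $(p,q)\in H^1\oplus L^2$ in \cite{BK24}, and proved in \cite{BK24a}, \cite{BK24b} that the spectral mappings are analytic bijections on a small ball. Their reduction to a Hill equation with an energy-dependent potential \cite{BK24c} uses smallness, and \cite{BK24} leaves the case of large coefficients open. Some restriction on large coefficients is needed for a theory like that of the Hill operator: the eigenvalues of \eqref{3p} can collide and leave the real line \cite{BK21}, and solutions of \eqref{gbe} can blow up \cite{KL77}. More recently, Bondarenko \cite{Bo26} recovered a related operator, with imaginary $q$, from the three-point spectrum and an additional two-point spectrum. Chen and Shan \cite{CS26} proved global well-posedness of the periodic equation for small data in $H^{-1/2}\oplus H^{-3/2}$; see also \cite{HG26} for the line.

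In this paper we remove the smallness assumption. We keep only its qualitative consequence, that the eigenvalues of \eqref{3p} are real and simple, and solve the inverse problem on the whole class so defined.

As in \cite{MO75}, the quasimomentum turns out to be a conformal map onto a slit domain. The new difficulty is that the slits cannot be prescribed. There are two on each of the lines $\Im k=\pi n$, and their positions are coupled by infinitely many transcendental conditions. We show that these conditions describe the equilibrium of positive and negative charges in a polynomial field. The field is cubic along each line, so the energy is not bounded below, and neither existence nor uniqueness follows from minimization. We obtain both from a comparison principle, which says that the horizontal component of the field increases with the mean value of $p$.

Several ingredients come from elsewhere. We use Krichever's finite-gap construction \cite{Kr77} and its real form \cite{DN89}. Curves with one divisor point on each oval also describe the periodic heat operator \cite{Kr89}. The actions are the period integrals of Flaschka and McLaughlin \cite{FM76}. A parametrization of real curves by such periods appears, for Harnack curves, in \cite{KO06}. The relation between equilibrium measures and spectral curves is familiar from \cite{LL83}, \cite{DKM98}, \cite{BB09}. Our angles are an Abel map defined by potential theory, in the spirit of \cite{SY97}.

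\subsection{The Riemann surface and the divisor}
Let $\gH$ be the space of real pairs $u=(p,q)\in H^1(\T)\oplus L^2(\T)$ with $\int_0^1q\,dx=0$. The last condition only fixes the origin of $\la$. Put
$$
a=\int_0^1p\,dx,\qquad H(u)=\int_0^1\Big(\frac{q^2}2+\frac{p'^2}6-\frac49p^3\Big)dx .
$$
The eigenvalues of \eqref{3p} are the zeros of the entire function
\begin{equation}\label{Delta}
\Delta(\la,s)=\frac{\det\big(y_l(s+m-1)\big)_{m,l=1}^3}{\mathrm{Wr}(y_1,y_2,y_3)},
\end{equation}
where $y_1,y_2,y_3$ is any basis of solutions of $Ly=\la y$ and $\mathrm{Wr}$ is the Wronskian. Define
$$
\cU=\{u\in\gH:\ \text{for every } s\in\R \text{ all zeros of }\Delta(\cdot,s)\text{ are real and simple}\}.
$$
This class contains the small ball studied in \cite{BK24}.

Let $M(\la)$ be the monodromy matrix, and let $\Gamma$ be the normalization of the curve $\det(M(\la)-\tau)=0$. Complex conjugation acts on $\Gamma$. Its fixed points are called \emph{real}, and compact curves of real points are called \emph{ovals}. Near each point of $\Gamma$ there is a nonzero solution $\psi(\cdot,P)$, analytic in $P$, of
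$$
L\psi=\la(P)\psi,\qquad \psi(x+1,P)=\tau(P)\psi(x,P).
$$
It is unique up to a nonvanishing factor, and it can be chosen real at real points. The \emph{divisor} of $u$ is the set of zeros of $\psi(0,\cdot)$.

Now we describe the surfaces. Write $k=\xi+i\eta$ and $\Z_0=\Z\setminus\{0\}$. We call the line $\R_n=\R+i\pi n$, $n\ge1$, the $n$-th \emph{level}, and we identify it with $\R$ by means of $\xi$. Let $\cI$ be the set of sequences $I=(I_j)_{j\in\Z_0}$ with $I_j\ge0$ and $\sum j^2I_j<\infty$. Given $(a,I)\in\R\times\cI$, consider signed measures
$$
\nu=\sum_{n\ge1}(\nu_n-\nu_{-n}),
$$
where $\nu_j$ is a positive compactly supported measure of mass $I_j$ on $\R_{|j|}$. Put
\begin{align}
F(k)&=\Im\Big(\frac{k^4}4+ak^2\Big)+\int\log\Big|\frac{k-\bar\kappa}{k-\kappa}\Big|\,d\nu(\kappa),\label{F}\\
\la(k)&=k^3+2ak+\int\frac{2\Im\kappa}{(k-\kappa)(k-\bar\kappa)}\,d\nu(\kappa).\label{lam}
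\end{align}
Off the support we have $\la=F_\eta+iF_\xi$. We write $h=\Im\la=F_\xi$.

\begin{definition}\label{defeq}
The measure $\nu$ is an \emph{equilibrium} with parameters $(a,I)$ if each level $\R_n$ contains a point $w_n$, called a \emph{wall}, such that:

i) $\supp\nu_{-n}<w_n<\supp\nu_n$ and $h(w_n)<0$;

ii) $F$ attains its minimum over $[w_n,\infty)$ at every point of $\supp\nu_n$, and its maximum over $(-\infty,w_n]$ at every point of $\supp\nu_{-n}$.
\end{definition}

We will see that on $\R_n$ the function $h$ of an equilibrium vanishes exactly on two segments, $S_{-n}$ on the left and $S_n$ on the right. If $I_j=0$, then $S_j$ is a point. Otherwise $S_j=\supp\nu_j$ is a \emph{slit}, and its two sides form a closed curve $\gamma_j$.

\begin{theorem}\label{T1}
i) Let $u\in\cU$. There is an equilibrium $\nu$, with $a=\int_0^1p\,dx$ and $I\in\cI$, such that a branch $k$ of $\log\tau$ maps $\Gamma$ without its ovals conformally onto the complement of the slits $S_j,\bar S_j$. In this coordinate $\la$ is given by \eqref{lam}, and the ovals correspond to the curves $\gamma_j$, $I_j>0$. The divisor has one point on each oval and no other points. Moreover,
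\begin{equation}\label{trace}
I_j=\frac1{2\pi}\Big|\oint_{\gamma_j}\la\,dk\Big|,\qquad H(u)=-\frac49a^3+6\int\xi\eta\,d\nu .
\end{equation}

ii) Conversely, take any equilibrium and any point on each curve $\gamma_j$, $I_j>0$. Then exactly one $u\in\cU$ has this equilibrium and this divisor.
\end{theorem}

\noindent{\bf Remark.} The interval $\la(\gamma_j)$ is a pseudo-gap in the terminology of \cite{BK24}, and its ends are branch points. A point of $\gamma_j$ is an eigenvalue in this interval together with a choice of sheet. These are the three kinds of data proposed in \cite{BK24}. Our index $j$ corresponds to $-j$ there.

\subsection{Actions and angles}
The next theorem lists all equilibria.

\begin{theorem}\label{T2}
There is a function $a_*:\cI\to\R$ such that an equilibrium with parameters $(a,I)$ exists if and only if $a<a_*(I)$. The equilibrium is unique. The set $\{a<a_*(I)\}$ is open in $\R\times\cI$ for the $\ell^1$ topology on $\cI$, and
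\begin{equation}\label{astar}
\Big|a_*(I)-\frac{\pi^2}2\Big|\le C(\ve+\ve^{2/3}),\qquad \ve=\sum_{j\in\Z_0} I_j,
\end{equation}
with an absolute constant $C$. As $a\uparrow a_*(I)$, the distance between $S_{-1}$ and $S_1$ tends to zero.
\end{theorem}

Let $\ell^2_1$ be the Hilbert space of complex sequences $\zeta=(\zeta_j)_{j\in\Z_0}$ with $\sum j^2|\zeta_j|^2<\infty$, and let $|\zeta|^2=(|\zeta_j|^2)_{j\in\Z_0}$. The linear part of \eqref{gbe} generates a group on $\gH$, and the nonlinearity is locally Lipschitz on $\gH$. Hence \eqref{gbe} has unique local solutions, understood in the sense of Duhamel's formula.

\begin{theorem}\label{T3}
There is a homeomorphism
$$
\Phi:\cU\to\big\{(a,\zeta)\in\R\times\ell^2_1:\ a<a_*(|\zeta|^2)\big\}
$$
such that $a=\int_0^1p\,dx$ and $|\zeta_j|^2=I_j$. There are continuous real functions $\omega_j(a,I)$ such that the solution of \eqref{gbe} with $u(0)\in\cU$ is given for all $t\in\R$ by
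\begin{equation}\label{flow}
a(t)=a(0),\qquad \zeta_j(t)=e^{-i\omega_j(a,I)t}\zeta_j(0),\qquad j\in\Z_0 .
\end{equation}
\end{theorem}

\begin{corollary}\label{Cor}
The class $\cU$ is contractible. Coefficients with finitely many ovals are dense in $\cU$. The isospectral sets in $\cU$ are compact tori, and the solutions on them are almost periodic in time.
\end{corollary}

\noindent{\bf Remark.} 1) Every $\zeta\in\ell^2_1$ occurs, however large it is. In the case $a=0$ of \cite{BK24}, the estimate \eqref{astar} shows that the range contains all $\zeta\in\ell_1^2$ with small $\ell^2$ norm, with no bound on the energy.

2) We do not prove that $\Phi$ is analytic or symplectic, and we do not treat coefficients with multiple or non-real three-point eigenvalues.

\section{High energy estimates and slit functions}

\subsection{The Floquet solution at high energy}
Put $r=p-a$, $\langle f\rangle=\int_0^1f\,dx$ and $\|f\|_*=\sum_m|\hat f_m|$, where $\hat f_m$ are the Fourier coefficients. Introduce
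\begin{gather*}
k_j^o=\frac{\pi j}{\sqrt3}+i\pi|j|,\qquad
\cG_R=\big\{k:\ |k|\ge R,\ |k-k_j^o|\ge1,\ |\bar k-k_j^o|\ge1\ \ \forall j\in\Z_0\big\},\\
\Pi_N=\big\{k:\ |\xi|<\pi N,\ |\eta|<\pi(N+\tfrac12)\big\}.
\end{gather*}
For fixed $n\in\Z$ and large $N$ the contour $\pa\Pi_N+i\pi n$ lies in $\cG_R$.

\begin{lemma}\label{Lhe}
Let $B\subset\gH$ be bounded. There are $R,\delta,C>0$ with the following properties.

i) For $(u,k)\in B\times\cG_R$ there is exactly one periodic function $v$ with $\langle v\rangle=0$, $\|v\|_*\le\delta$, such that $\psi=\exp(kx+\int_0^xv)$ satisfies $L\psi=\Lambda\psi$ for some $\Lambda=\Lambda(k)\in\C$. Both $v$ and $\Lambda$ are analytic in $k$ and continuous under weak convergence in $B$, and
$$
\|v\|_*+|\Lambda(k)-k^3-2ak|\le C/|k|.
$$

ii) As $k\to+\infty$ along $\R$, we have $\|kv+\frac23r\|_*\to0$ and
\begin{equation}\label{odd}
k^3\Big(\frac{\Lambda(k)-\Lambda(-k)}2-k^3-2ak\Big)\to\frac23\Big(H(u)+\frac49a^3\Big).
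\end{equation}
\end{lemma}

\begin{proof}
i) Separating the mean value in the Riccati equation for $k+v$, we obtain the equivalent system
\begin{gather}
\Lambda=k^3+2ak+\langle3kv^2+v^3+2rv\rangle,\label{R1}\\
v=v_1-\cT\big(\tfrac32(v^2)'+3kv^2+v^3+2rv\big),\qquad v_1=-\cT(2kr+r'+q).\label{R2}
\end{gather}
Here $\cT$ annihilates constants and divides the $m$-th Fourier coefficient by
$$
t_m=3(k+i\pi m)^2-\pi^2m^2+2a .
$$
Let $\delta_m\ge1$ be the distance from $k$ to the pair of points $-i\pi m\pm\pi m/\sqrt3$. For large $R$ we have $|t_m|\ge c(|k|+|m|)\delta_m$. Moreover,
$$
\sum_{m\ne0}\delta_m^{-2}\le C,\qquad \frac1{|m|\delta_m}\le\frac C{|k|}\Big(\frac1{|m|}+\frac1{\delta_m}\Big).
$$
The Cauchy--Schwarz inequality gives $\|v_1\|_*\le C/|k|$. The operators $k\cT$ and $\cT\pa$ are uniformly bounded in the algebra norm $\|\cdot\|_*$. Hence \eqref{R2} is a contraction on a small ball, and its solution satisfies $\|v\|_*\le C/|k|$. The equation gives $v\in H^1$ and then $v\in H^2$. The maps $u\mapsto r$ and $u\mapsto v_1$ take weak convergence to convergence in $\|\cdot\|_*$. This proves i).

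ii) Let $k\to\pm\infty$. Then $|t_m|\ge c(k^2+m^2)$, so $k^2\cT\to\frac13$ and $k\cT\pa\to0$ strongly on functions with zero mean. Hence $kv_1$ and $kv$ tend to $-\frac23r$. It follows that $k(3kv^2+2rv)\to0$, and \eqref{R2} gives $\|v-v_1\|_*=o(k^{-3})$. By \eqref{R1},
$$
\Lambda-k^3-2ak=\langle3kv_1^2+2rv_1\rangle-\tfrac8{27}k^{-3}\langle r^3\rangle+o(k^{-3}).
$$
By Parseval's identity, the part of $\langle3kv_1^2+2rv_1\rangle$ that is odd in $k$ equals
$$
k\sum_{m\ne0}\frac{(4\pi^2m^2-8a)|\hat r_m|^2+3|\hat q_m|^2}{|t_m|^2}.
$$
So the limit in \eqref{odd} is $\langle\frac19r'^2-\frac89ar^2+\frac13q^2-\frac8{27}r^3\rangle=\frac23(H+\frac49a^3)$.
\end{proof}

The map $k\mapsto(\Lambda(k),e^k)$ lifts to a map $P(k)$ of $\cG_R$ into $\Gamma$. Put $z_N=\frac{2\pi}{\sqrt3}(N+\frac12)$. For large $N$ the equation $|\Lambda(k)|=z_N^3$ defines a closed curve $C_N\subset\cG_R$ at distance $O(1/N)$ from the circle $|k|=z_N$. It covers the circle $|\la|=z_N^3$ three times, and the three points over a given $\la$ have distinct values of $e^k$. Thus $P(k)$ identifies $C_N$ with the full preimage of this circle in $\Gamma$.

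We use the following counting result \cite[Theorem~1.1 and Section~5]{BK21}.

\smallskip
(C) {\it For every $u\in\gH$, every $s$ and all large $N$, the function $\Delta(\cdot,s)$ has exactly $2N$ zeros, counted with multiplicity, in the disc $|\la|<z_N^3$.}

\subsection{Slit functions}
Consider a locally finite family of disjoint nondegenerate compact segments $S$ on the levels. Let $K$ be the complement of all $S$ and $\bar S$. An analytic function $\la$ on $K$ is a \emph{slit function} if:
\begin{itemize}
\item $\la(\bar k)=\overline{\la(k)}$;
\item $\la$ extends continuously to the upper and lower sides of each slit, with real values $\la_+$ and $\la_-$;
\item $\cG_R\subset K$ for some $R$, and $\la=k^3+2ak+o(1)$ as $k\to\infty$ in $\cG_R$, for some $a \in \R$.
\end{itemize}
Glue each side of $S$ to the mirror side of $\bar S$. This gives a Riemann surface $\hat K$ whose real points are the axis $\R$ and one oval for each $S$. The functions $\la$ and $e^k$ are analytic on $\hat K$. By the argument principle on $\pa\Pi_N$, the function $\la$ takes every value three times. Every real value is taken on $\R$. A value taken on an oval is taken there at least twice, counted with multiplicity. A real value taken at a non-real point is also taken at the conjugate point. Therefore:

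\smallskip
(D) {\it The $\la$-images of distinct ovals are disjoint. They contain no value taken in $K\setminus\R$. Each real value is taken at most once in $K\cap\C_+$.}
\smallskip

For $n\ge1$ define
$$
d_n(k)=\la(k+i\pi n)-\la(k-i\pi n),\qquad \rho_n=-d_n^2/4 .
$$
On a slit of the level $\R_n$ we have $d_n(\xi\pm i0)=\pm(\la_+-\la_-)$. Hence $\rho_n$ is analytic in the strip $|\eta|<\pi$. On $\R$ it equals $-\frac14(\la_+-\la_-)^2$ on the slits and $h(\xi+i\pi n)^2$ off them, where $h=\Im\la$.

\begin{lemma}\label{L4}
The function $\rho_n$ has at most four real zeros, counted with multiplicity. It has exactly four if any two distinct points of $\hat K$ with equal values of $(\la,e^k)$ are conjugate.
\end{lemma}

\begin{proof}
On $\pa\Pi_N$ we have $d_n=6\pi ink^2(1+o(1))$, so $\rho_n$ has winding number $4$ there. Inside, $\rho_n$ is analytic except on finitely many segments $\Sigma$ on the lines $\eta=\pi m$, $m\ne0$. We compute the winding number of $d_n$ along a small counterclockwise loop around a maximal such segment.

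Let $|m|\ne n$. For $k\in\Sigma$, join the upper and lower values of $\la(k+i\pi n)$ by a segment, and do the same for $\la(k-i\pi n)$. At least one of these two points lies on a slit. They belong to the different levels $|m+n|$ and $|m-n|$, so by (D) the two segments are disjoint. Thus the linear homotopy between the upper and lower values of $d_n$ avoids zero, and the winding number is $0$.

Let $|m|=n$. Then one of the points $k\pm i\pi n$ is real, and $d_n$ is real on both sides of $\Sigma$. By reflection, the winding number is half the number of zeros of $d_n$ on the corresponding oval, so it is nonnegative.

This proves the upper bound. A non-real zero of $d_n$, including a zero on a side of some $\Sigma$, gives two distinct non-conjugate points with equal $(\la,e^k)$. If there are no such points, all four zeros are real.
\end{proof}

\begin{lemma}\label{Lrig}
Let $g$ be meromorphic on $\hat K$ and real at the real points. Suppose that $g$ has at most one simple pole on each oval and no other poles, and that $g\to1$ uniformly on $\pa\Pi_N$ as $N\to\infty$. Then $g=1$.
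\end{lemma}

\begin{proof}
Let $c\ne1$ be real. For large $N$, the number of $c$-points of $g$ inside $\pa\Pi_N$ equals the number of poles. Each oval with a pole contains a $c$-point, so there are no $c$-points on $\R$. Hence $g=1$ on $\R$.
\end{proof}

\section{The direct problem}

\subsection{The quasimomentum}
In this section $u\in\cU$. We call $\mu$ a \emph{fixed} eigenvalue if $\Delta(\mu,s)=0$ for all $s$. This is the case if $Ly=\mu y$ has two independent Floquet solutions with the same multiplier, since a combination of them vanishes at any given point.

\begin{lemma}\label{Lloc}
i) For each $s$ the zeros of $\psi(s,\cdot)$ are real and simple, and their projections are distinct eigenvalues of \eqref{3p}.

ii) If $\la(P)$ is a fixed eigenvalue, then $\psi(\cdot,P)$ has no zeros.
\end{lemma}

\begin{proof}
Fix $\mu\in\C$. For $\la\ne\mu$ near $\mu$, use in \eqref{Delta} the basis $\psi(\cdot,P_l)$, where $P_1,P_2,P_3$ are the points over $\la$. This gives
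$$
\Delta(\la,s)=c(\la)\,\psi(s,P_1)\psi(s,P_2)\psi(s,P_3),
$$
where $c$ does not depend on $s$. The product of the last three factors is analytic at $\mu$. Its order there is the total multiplicity of the zeros of $\psi(s,\cdot)$ over $\mu$. This order is $0$ outside a discrete set of $s$. Hence $c$ is analytic at $\mu$, and $c(\mu)=0$ if $\mu$ is fixed. The zeros of $\Delta(\cdot,s)$ are real and simple, and the zeros of $\psi(s,\cdot)$ are symmetric under conjugation. Both statements follow.
\end{proof}

\begin{lemma}\label{Lconf}
A branch $k$ of $\log\tau$ identifies $\Gamma$ with a surface $\hat K$, and $\la$ with a slit function that equals $\Lambda$ on $\cG_R$. If $P$ lies on an oval, then $\psi(\cdot,P)$ has a zero.
\end{lemma}

\begin{proof}
Each curve $C_N$ is connected and contains exactly two real points. Hence $\Gamma$ is connected, and its real points form one unbounded curve $\gamma_0$ and a locally finite family of ovals. By Lemma~\ref{Lloc}, at non-real points we can define
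\begin{equation}\label{qm}
k(P)=\int_0^1\frac{\psi'(x,P)}{\psi(x,P)}\,dx .
\end{equation}
This is an analytic branch of $\log\tau$. It satisfies $k(\bar P)=\overline{k(P)}$ and inverts the map $P(k)$. It extends analytically to each real curve from either side, and there $\Im k$ is a constant multiple of $\pi$. On $\gamma_0$ the constant is zero, by Lemma~\ref{Lhe}. Thus $k$ is analytic on the complement $\Gamma'$ of the ovals, and it maps each side of an oval onto a horizontal segment.

Apply the argument principle to the part of $\Gamma'$ bounded by $C_N$ and the sides of the ovals. A closed curve contained in a segment does not wind around any point off this segment. So each point inside $C_N$ and off the segments has exactly one preimage. Since $k$ is open, it is injective on $\Gamma'$ and omits the segments. By the argument principle again, a collar of one side of an oval is mapped onto a neighborhood of its segment, with the segment removed. Injectivity now shows that the segments are disjoint. The two sides of an oval give conjugate segments, so these do not lie on $\R$. This proves the first statement.

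If $\psi(\cdot,P)$ had no zeros at a point $P$ of an oval, then \eqref{qm} would be continuous and real at $P$. This contradicts $\Im k\ne0$ on the oval.
\end{proof}

\begin{lemma}\label{Ltwo}
The zero set of $h=\Im\la$ on $\R_n$ has two components $S_{-n}<S_n$, each a slit or a point. The function $h$ is negative between them and positive on the two remaining half-lines. Inside a slit $S_j$ the function $f=(\la_--\la_+)/2\pi$ has the sign of $j$.
\end{lemma}

\begin{proof}
{\it Step 1. Distinct points $P,P'$ with equal $(\la,\tau)$ are conjugate.} Suppose that $P$ lies on an oval, so that $\psi(\cdot,P)$ has a zero. If $\psi(\cdot,P')$ is proportional to $\psi(\cdot,P)$, this contradicts Lemma~\ref{Lloc}~i). Otherwise $\la(P)$ is fixed, which contradicts Lemma~\ref{Lloc}~ii).

So both points lie in $K$, and one of them, say $P$, is non-real. The two solutions are independent, since otherwise \eqref{qm} would give $k(P)=k(P')$. Hence $\la(P)$ is a fixed eigenvalue, and so it is real. If $P'\ne\bar P$, then $P'$ is the third point over $\la(P)$, and it is real. The solution $\psi(\cdot,P')$ is real and has no zeros, by Lemma~\ref{Lloc}~ii). Every real combination of $\Re\psi(\cdot,P)$ and $\Im\psi(\cdot,P)$ has a zero, because $\Im k(P)\ne0$. We get three independent solutions with the same multiplier. Then the matrix in \eqref{Delta} has rank one, and the eigenvalue is multiple. This is a contradiction.

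{\it Step 2. Each slit accounts for exactly two zeros of $\rho_n$.} By Step 1, $\la_+\ne\la_-$ inside a slit. At an end $k_0$ use the local parameter $z=\sqrt{k-k_0}$ on $\Gamma$. Then $d_n=\la(z)-\la(-z)$ and $\pa_z\tau(0)=0$. If the zero of $\rho_n$ at this end is multiple, then also $\pa_z\la(0)=0$. In that case $\pa_z\psi$ at $z=0$ is a Floquet solution with the same $(\la,\tau)$ as $\psi$. Choose $s$ with $\psi(s,k_0)=0$. If $\pa_z\psi$ is a multiple of $\psi$, then $\psi(s,\cdot)$ has a multiple zero. Otherwise the eigenvalue is fixed. Both cases contradict Lemma~\ref{Lloc}.

{\it Step 3. Each real zero of $d_n$ off the slits is simple.} Let it have order $m$, and let $P\in\R_n$ be the corresponding point. The projection $\la$ is unramified at $P$ and $\bar P$. The multipliers $\tau_1(\la),\tau_2(\la)$ on these two sheets differ by a function with a zero of order $m$ at $\la(P)$. The two Floquet solutions are independent by \eqref{qm}. Complete them to an analytic basis in \eqref{Delta}. All $2\times2$ minors of their columns are divisible by $\tau_1-\tau_2$, and hence so is $\Delta$. Thus $m=1$.

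By Step 1 and Lemma~\ref{L4}, $\rho_n$ has four real zeros. By Steps 2 and 3 there are two components. Near a component $[\alpha,\beta]$ we have $d_n=2ig(k)\sqrt{(k-\alpha)(k-\beta)}$, where $g$ is real and nonzero on $[\alpha,\beta]$, and the root is positive to the right of $\beta$. So $h$ changes sign across each component. Since $h>0$ for large $|\xi|$, the sign of $g$ is $\sign j$. Finally, $f=\pi^{-1}g\sqrt{(\xi-\alpha)(\beta-\xi)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}~i)}
For each $s$, every set $\la(S_j)$ contains an eigenvalue. If $S_j$ is a point, this is a fixed eigenvalue. If $S_j$ is a slit, then the number of zeros of $\psi(s,\cdot)$ on its oval does not depend on $s$, by Lemma~\ref{Lloc}~i) and Hurwitz's theorem, and it is positive by Lemma~\ref{Lconf}. The sets $\la(S_j)$ are disjoint by (D).

For large $|j|$ the segment $S_j$ lies in the unit disc about $k_j^o$. Indeed, on a high level and outside these discs, $h$ has the sign of $\Im(k^3+2ak)$ by Lemma~\ref{Lhe}. Hence for large $N$ exactly $2N$ of the segments lie inside $C_N$. By (C), they account for all the eigenvalues. So $\psi(s,\cdot)$ has exactly one zero on each oval and no other zeros.

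Let $d\nu=f\,d\xi$ on the slits. Apply Cauchy's formula to $\la-k^3-2ak$ in $\Pi_N$ and let $N\to\infty$. This gives \eqref{lam}, with the integral summed level by level. For real $k$ and $\kappa=\xi+i\eta$ we obtain
$$
\frac{\la(k)-\la(-k)}2-k^3-2ak=\int\frac{4k\,\xi\eta}{|k-\kappa|^2|k+\kappa|^2}\,d\nu(\kappa).
$$
For large $|j|$, the measure $\xi\eta\,d\nu$ on $S_j$ is positive and has mass comparable to $j^2I_j$. Also $|k\pm\kappa|\ge c|k|$ there. Multiply by $k^3$, let $k\to+\infty$ and use \eqref{odd}. Fatou's lemma gives $I\in\cI$, and dominated convergence then gives \eqref{trace}. By Lemma~\ref{Ltwo}, $\nu$ is an equilibrium. \qed

\section{The equilibrium problem}

\subsection{Structure of an equilibrium}
For a measure $\mu$ on $\R$ put
$$
U^\mu(\xi)=-\int\log|\xi-t|\,d\mu(t),\qquad C^\mu(k)=\int\frac{d\mu(t)}{k-t}.
$$
We use two standard facts about a compact segment $T$ and a smooth real function $Q$ on it.

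\smallskip
(A) \cite[Ch.~I]{ST97} {\it For each $m\ge0$ there is exactly one positive measure $\mu$ of mass $m$ on $T$ such that $Q+U^\mu$ attains its minimum over $T$ at every point of $\supp\mu$. Its potential is continuous. It minimizes $\int(U^\mu+2Q)\,d\mu$, and hence depends weakly continuously on $(m,Q)\in[0,\infty)\times C(T)$.}

\smallskip
(B) \cite{DKM98} {\it If $Q$ is real analytic and $\supp\mu$ lies in the interior of $T$, then
$$
(Q'-C^\mu)^2=Q'(k)^2-2\int\frac{Q'(k)-Q'(t)}{k-t}\,d\mu(t).
$$
The right side is an analytic function $\rho$, and $\mu$ has the density $\pi^{-1}\sqrt{\max(-\rho,0)}$.}
\smallskip

Put $\ve=\sum I_j$, $E=\ve+\ve^{2/3}$ and $b_n=(\pi^2n^2-2a)/3$.

\begin{lemma}\label{Lstr}
Let $\nu$ be an equilibrium.

i) The function \eqref{lam} is a slit function, and the conclusions of Lemma~\ref{Ltwo} hold for it. Moreover, $d\nu=f\,d\xi$, and $S_j$ is a point exactly when $I_j=0$.

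ii) There is an absolute constant $C_0$ such that $b_1\ge-C_0E$. If $b_n>C_0E$, then $h<0$ on the interval $|\xi|\le\frac12\sqrt{b_n}$ of $\R_n$.

iii) The segments on each level are bounded, and there are $N,C$ such that
\begin{equation}\label{loc}
S_j\subset k_j^o+[-\tfrac12,\tfrac12],\qquad |S_j|\le C\sqrt{I_j}/|j|,\qquad |j|>N .
\end{equation}
All these bounds are uniform for bounded $a$ and $\ve$.
\end{lemma}

\begin{proof}
On $\R_n$ write $F=Q_n+U^{\sigma_n}$, where $\sigma_n=\nu_n-\nu_{-n}$. The other charges and all mirror charges are at distance at least $\pi$. So $Q_n$ is analytic in the strip $|\eta|<\pi$, and on $\R$
\begin{equation}\label{Qn}
Q_n'=3\pi n(\xi^2-b_n)+O(\ve),\qquad Q_n''=6\pi n\xi+O(\ve),
\end{equation}
with absolute constants. The formula \eqref{lam} gives
\begin{equation}\label{An}
\la(k+i\pi n)=A_n(k)+i\big(Q_n'-C^{\sigma_n}\big)(k),
\end{equation}
where $A_n$ is analytic in the strip and real on $\R$. Thus $\rho_n=(Q_n'-C^{\sigma_n})^2$. By (B), applied separately to $\nu_n$ and $\nu_{-n}$, this function is analytic across the support. Moreover,
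\begin{equation}\label{rho}
\rho_n(k)=Q_n'(k)^2-2\int\frac{Q_n'(k)-Q_n'(t)}{k-t}\,d\sigma_n(t).
\end{equation}
Indeed, the difference of the two sides is $(C^{\sigma_n})^2-2\int\frac{Q_n'(t)}{k-t}d\sigma_n(t)$, which is entire and vanishes at infinity. Hence the support of $\sigma_n$ consists of finitely many segments, on which $\la$ has continuous real boundary values, and $d\nu=f\,d\xi$.

The compact set $Z_n=\{\xi:\rho_n(\xi)\le0\}$ contains the support. It is nonempty, since $h(w_n)<0$ and $h>0$ for large $|\xi|$. Let $X=\max_{Z_n}|\xi|$. By \eqref{Qn} and \eqref{rho} we have $Q_n'^2\le C\ve(nX+\ve)$ on $Z_n$, and so
\begin{equation}\label{Zn}
|\xi^2-b_n|\le C\big(\ve+\sqrt{\ve X}\big),\qquad\xi\in Z_n .
\end{equation}
Young's inequality gives $0\le X^2\le2b_n+CE$. This bounds $X$ from above and $b_1$ from below. Let $b_n>C_0E$ with $C_0$ large. Then $X\le2\sqrt{b_n}$, and \eqref{Zn} gives $\xi^2\ge b_n/2$ on $Z_n$. For $|\xi|\le\frac12\sqrt{b_n}$ we get
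$$
h\le-\tfrac94\pi nb_n+C\ve+C\ve b_n^{-1/2}<0 .
$$
This proves ii).

By \eqref{Zn}, $Z_n$ lies within distance $o(1)$ of the points $\pm\pi n/\sqrt3$ as $n\to\infty$. Dominated convergence in \eqref{lam} shows that $\la$ is a slit function. By Lemma~\ref{L4}, $\rho_n$ has at most four real zeros. On the other hand, it has at least two to the right of the wall. If $I_n>0$, this is because $\rho_n$ is negative somewhere there, and positive at $w_n$ and at $+\infty$. If $I_n=0$, then $h$ has a zero there, which is a double zero of $\rho_n=h^2$. The same holds on the left. So there are exactly two zeros on each side, and i) follows.

The inclusion in \eqref{loc} follows from \eqref{Zn} and ii). For large $n$, the field $Q=Q_n-U^{\nu_{-n}}$ acting on $\nu_n$ satisfies $cn^2\le Q''\le Cn^2$ on $S_n$. By (B), $Q'^2\le Cn^2I_n$ at both ends of $S_n$. Hence $cn^2|S_n|\le Cn\sqrt{I_n}$. The case $j<0$ is the same.
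\end{proof}

Any point between $S_{-n}$ and $S_n$ is therefore a wall. For $S_j=[\alpha_j,\beta_j]+i\pi|j|$ we parametrize $\gamma_j$ counterclockwise by
\begin{equation}\label{theta}
\xi=\tfrac12(\alpha_j+\beta_j)+\tfrac12(\beta_j-\alpha_j)\cos\vt,
\end{equation}
where $0<\vt<\pi$ corresponds to the upper side.

We write $\nu^m\to\nu$ if $(a^m,I^m)\to(a,I)$ in $\R\times\ell^1$ and $\nu_j^m\to\nu_j$ weakly for each $j$. Suppose that all these measures are equilibria. Then \eqref{An} and \eqref{rho} show that $A_n^m\to A_n$ and $\rho^m_n\to\rho_n$ locally uniformly. Hence the ends of each $S_j^m$ converge, and the values of $\la^m$ on $\gamma_j^m$ converge uniformly in $\vt$. By \eqref{loc}, the series $\sum|S_j^m|$ converge uniformly in $m$.

\subsection{Perturbation of an equilibrium}
Let $T=(T_j)_{j\in\Z_0}$ be disjoint nondegenerate compact segments, $T_j\subset\R_{|j|}$. We call $\nu$ a \emph{$T$-equilibrium} if $\supp\nu_j\subset T_j$ and $\sign(j)F$ attains its minimum over $T_j$ at every point of $\supp\nu_j$, for all $j$.

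\begin{lemma}\label{LT}
For every $(a,I)\in\R\times\cI$ there is exactly one $T$-equilibrium. If the parameters converge in $\R\times\ell^1$ to $(a,I)\in\R\times\cI$, then the $T$-equilibria converge, $\nu^m\to\nu$. In this case every limit point of $\supp\nu_j^m$ is a minimum point of $\sign(j)F$ on $T_j$.
\end{lemma}

\begin{proof}
The families $(\nu_j)$ with the given masses and supports in $T_j$ form a convex set, compact in the product of the weak topologies. Replace each $\nu_j$ by the measure given by (A) for the smooth field $\sign(j)F-U^{\nu_j}$. This map is continuous, so it has a fixed point by the Schauder--Tychonoff theorem. A fixed point is a $T$-equilibrium.

Let $\nu,\hat\nu$ be two $T$-equilibria and let $\sigma=\hat\nu-\nu$. Let $\sigma^N$ be the part of $\sigma$ on the first $N$ levels, and let $G$ denote the integral operator in \eqref{F}. The minimum conditions give $\int_{T_j}(\hat F-F)\,d\sigma\le0$ for each $j$. Hence $\int G\sigma\,d\sigma^N\le0$. The kernel of $G$ between levels $n\le N<n'$ is at most $\log(2N+1)$. Therefore
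$$
\int G\sigma^N d\sigma^N\le4\ve\log(2N+1)\sum_{|j|>N}I_j\to0 .
$$
The left side is a positive multiple of the Dirichlet integral of $G\sigma^N$, so $\sigma=0$.

If the parameters converge, then by (A) every weak limit point of $\nu^m$ is a $T$-equilibrium. So $\nu^m\to\nu$. Let $j>0$, $t^m\in\supp\nu^m_j$ and $t^m\to t$. Lower semicontinuity of the logarithmic kernel gives $F(t)\le\liminf F^m(t^m)$. The value $F^m(t^m)$ does not exceed the mean of $F^m$ over any subinterval of $T_j$, and this mean converges to that of $F$. Since $F$ is continuous, $F(t)=\min_{T_j}F$. The case $j<0$ is the same.
\end{proof}

In particular, {\it two equilibria with the same parameters and a common wall on each level coincide}.

\begin{lemma}\label{Loc}
Let $(a^m,I^m)\to(a,I)$ in $\R\times\ell^1$, where $I^m,I\in\cI$.

i) If $\nu$ is an equilibrium with parameters $(a,I)$, then for large $m$ there are equilibria $\nu^m$ with parameters $(a^m,I^m)$ such that $\nu^m\to\nu$.

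ii) Let $\nu^m$ be equilibria with parameters $(a^m,I^m)$. Suppose that each level contains an open interval $W_n$ on which all $h^m$ are negative. Then $\nu^m$ converge to an equilibrium with parameters $(a,I)$.
\end{lemma}

\begin{proof}
i) Fix a large $N$. For $n>N$ put $T_{\pm n}=k^o_{\pm n}+[-1,1]$ and $w_n=i\pi n$. For $n\le N$ fix a wall $w_n$, and choose segments $T_{\pm n}$ on its two sides that contain $S_{\pm n}$ in their interiors. Then $\nu$ is the $T$-equilibrium. Let $\nu^m$ be the $T$-equilibrium with parameters $(a^m,I^m)$. It suffices to show that, on each level, $h^m$ is negative between $T_{-n}$ and $T_n$ and positive on the two outer half-lines, with the supports in the interiors of $T_{\pm n}$.

For $n\le N$, Lemma~\ref{LT} shows that the supports of $\nu^m_{\pm n}$ accumulate only on $S_{\pm n}$. So $h^m-h\to0$ uniformly on $\R_n\setminus(T_n\cup T_{-n})$, where $|h|$ is bounded below. This gives the signs for large $m$.

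For $n>N$ and $k=k_n^o+t\in T_n$ we have
$$
F^m=\mathrm{const}+\sqrt3\pi^2n^2t^2+O(n)+U^{\nu_n^m},
$$
uniformly in $m$. The last term is bounded below on $T_n$, and its mean over $|t|\le\frac14$ is bounded above. If $N$ is large, all minimum points of $F^m$ therefore satisfy $|t|\le\frac12$. The same holds for $-F^m$ on $T_{-n}$. Then $h^m=3\pi n(\xi^2-b_n(a^m))+O(1)$ on the rest of the level, which gives the signs.

ii) Choose $T_{-n}$ and $T_n$ with their inner ends in $W_n$ and their outer ends far away. By Lemma~\ref{Lstr}~iii), all $\nu^m$ are $T$-equilibria. By Lemma~\ref{LT} they converge to a measure $\nu$, which is a $T$-equilibrium for every such choice. So $\supp\nu$ does not meet $W_n$, and $h\le0$ on $W_n$. There $h^2=\lim\rho_n^m$. By \eqref{rho}, this limit is real analytic on $\R$ and tends to infinity at $\pm\infty$. Hence $h<0$ at some point of $W_n$, and this point is a wall.
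\end{proof}

\subsection{The comparison principle}

\begin{lemma}\label{Lcomp}
Let $\nu$ and $\hat\nu$ be equilibria with parameters $(a,I)$ and $(\hat a,I)$, where $a<\hat a$. If they have a common wall on each level, then $h\le\hat h$ in $\C_+$.
\end{lemma}

\begin{proof}
For $I_j>0$ let $\Sigma_j$ be the convex hull of $S_j\cup\hat S_j$. These segments are disjoint, because of the common walls. Let $\Omega$ be the complement of all $\Sigma_j$ and $\bar\Sigma_j$. Put $\phi=\hat\la-\la-c$, where $c\in\R$ is such that $\phi$ does not vanish at the ends of any $S_j$ or $\hat S_j$, on either side. This excludes countably many $c$. We claim that the winding number of $\phi$ along a small counterclockwise loop around $\Sigma_j$ is nonnegative.

If $S_j\cap\hat S_j=\emptyset$, then $\Im\phi=\hat h-h$ has no zeros on $\Sigma_j$, by the sign rules of Lemma~\ref{Ltwo}. So the winding number is $0$.

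Otherwise $\Sigma_j$ consists of the segment $Y=S_j\cap\hat S_j$ and at most two end pieces. On both sides of $Y$ the function $\phi$ is real, and each zero there adds a positive multiple of $\pi$ to the increment of $\arg\phi$. On an end piece exactly one of $h,\hat h$ vanishes, so $\Im\phi\ne0$. Hence the passage around this piece adds $0$ or $\pm\pi$. It adds $\pm\pi$ only if $\phi_+$ and $\phi_-$ have opposite signs at the adjacent end of $Y$.

Suppose that the total increment is at most $-2\pi$. Then there are two end pieces, each adds $-\pi$, and $\phi_\pm$ have no zeros on $Y$. So $\phi_+$ and $\phi_-$ have opposite constant signs on $Y$. It follows that $\hat f-f=(\phi_--\phi_+)/2\pi$ has a constant sign on $Y$. On an end piece one of $f,\hat f$ is identically zero, so $\hat f-f$ has the same sign there as at the adjacent end of $Y$. Thus $\int_{\Sigma_j}(\hat f-f)\,d\xi\ne0$. This contradicts the equality of the masses, and the claim is proved.

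By symmetry the claim also holds for $\bar\Sigma_j$. On $\pa\Pi_N$ we have $\phi=2(\hat a-a)k+O(1)$. So $\phi$ has at most one zero in $\Omega$. Non-real zeros come in pairs, so there are none. Since $\hat\la-\la$ is an open map, it takes no real value in the connected set $\Omega\cap\C_+$. Its imaginary part is positive at $k=i\eta$ for large $\eta$. Hence $\hat h-h>0$ in $\Omega\cap\C_+$, and continuity completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}
Call $(a,I)$ \emph{admissible} if it has an equilibrium. The admissible set is open by Lemma~\ref{Loc}~i).

{\it Step 1.} Let $b_1>C_0E$. Consider the parameters $(a,tI)$, $0\le t\le1$. For $t=0$ the measure $\nu=0$ is an equilibrium. The set of admissible $t$ is open, and it is closed by Lemmas~\ref{Lstr}~ii) and~\ref{Loc}~ii). So $(a,I)$ is admissible. Its equilibrium is unique, since all the points $i\pi n$ are walls.

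{\it Step 2.} Let $\hat\nu$ be an equilibrium with parameters $(\hat a,I)$. Fix its walls $w_n$, taking $w_n=i\pi n$ whenever $b_n(\hat a)>C_0E$. These last points are walls of every equilibrium with parameters $(a,I)$, $a\le\hat a$. So only finitely many of the walls impose a condition.

Let $A$ be the set of $a\le\hat a$ for which there is an equilibrium $\nu(a)$ with the walls $w_n$. This equilibrium is unique by Lemma~\ref{LT}. By Lemma~\ref{Loc}~i), $A$ is open in $(-\infty,\hat a]$ and $\nu(a)$ is continuous. By Lemma~\ref{Lcomp}, for all $a\in A$ we have $h\le\hat h<0$ between $\hat S_{-n}$ and $\hat S_n$. So $A$ is closed, by Lemma~\ref{Loc}~ii). Hence $A=(-\infty,\hat a]$.

{\it Step 3.} Two equilibria with parameters $(\hat a,I)$ give two continuous families on $(-\infty,\hat a]$. The set where the families agree is closed. It is open, since near such a point the two families have common walls. By Step 1 it contains all sufficiently negative $a$. So the two equilibria coincide.

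Let $a_*(I)$ be the supremum of the admissible $a$. By Step 2 and openness, $(a,I)$ is admissible if and only if $a<a_*(I)$. Step 1 and the inequality $b_1\ge-C_0E$ give \eqref{astar}. By uniqueness and Lemma~\ref{Loc}~i), the equilibrium depends continuously on its parameters.

{\it Step 4.} Let $a\uparrow a_*(I)$. By Step 2, the intervals $W_n(a)$ between $S_{-n}$ and $S_n$ decrease. Suppose that $W_1(a)$ does not shrink to a point. As in the proof of Lemma~\ref{Loc}~ii), no limit of the functions $\rho_1$ vanishes on an interval. So $\max_{\R_1}(-h)\ge c>0$. The function $\max(-h,0)$ is bounded and subharmonic in the strip $0<\eta<\pi n$, and it vanishes on $\R$. Hence $\max_{\R_n}(-h)\ge c$ for all $n$. For each $n$ the functions $\rho_n$ are locally equicontinuous, by \eqref{rho}. So no $W_n(a)$ shrinks to a point. Then Lemma~\ref{Loc}~ii) shows that $(a_*(I),I)$ is admissible, which is a contradiction. \qed

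\section{The inverse problem}

\subsection{Finitely many slits}
Let $\nu$ be an equilibrium with finitely many slits. Adding the point $k=\infty$ to $\hat K$ gives a compact real surface with the maximal number of real curves. Let $D$ have one point on each oval $\gamma_j$. We use the following classical result \cite{Kr77}, \cite{DN89}.

\smallskip
{\it For all real $x,t$ there is a unique function $\psi(x,t,\cdot)$, meromorphic on $\hat K$ with at most simple poles at $D$, such that
$$
\psi=e^{kx+k^2t}\big(1+g_1(x,t)k^{-1}+\dots\big),\qquad k\to\infty .
$$
It is real analytic in $(x,t)$ and real at the real points. Its divisor has the form $D(x,t)-D$, where $D(x,t)$ has one point on each oval. It satisfies $\psi_t=\psi''-2g_1'\psi$. If $\la=k^3+2ak+O(k^{-1})$ is real and has no other poles, then $L\psi=\la\psi$ for an operator $L=\pa^3+p\pa+\pa p+q$ with smooth real coefficients, where $p=a-\frac32g_1'$. The pair $(p,q)$ solves \eqref{gbe}.}

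\begin{lemma}\label{Lfg}
For each $t$ this pair $u=(p,q)$ belongs to $\cU$, has the equilibrium $\nu$, and has the divisor $D(0,t)$. Its norm in $\gH$ is bounded in terms of upper bounds for $|a|$ and $\sum j^2I_j$ only.
\end{lemma}

\begin{proof}
The function $e^k$ is analytic and nonzero on $\hat K$. By uniqueness, $\psi(x+1,t,\cdot)=e^k\psi(x,t,\cdot)$. So $g_1,p,q$ are periodic and $\langle p\rangle=a$. Lemma~\ref{Lhe}, applied to $(p,q-\langle q\rangle)$, gives $\la-\langle q\rangle=\Lambda$ for large real $k$. Hence $\langle q\rangle=0$ and $\la=\Lambda$.

For $k\in K$ the solution $\psi(\cdot,t,k)$ has no zeros, and \eqref{qm} holds by analytic continuation. If $S_j$ is a point, the solutions at $S_j$ and $\bar S_j$ are independent and have the same multiplier. So $\la(S_j)$ is an eigenvalue of \eqref{3p} for all $s$.

Let $S_j$ be a slit. The point of $D(x,t)$ on $\gamma_j$ is not constant in $x$. Otherwise the solutions at the other points of $\gamma_j$ would be real and have no zeros, whereas $\Im k\ne0$ there. So $\psi$, multiplied by a local parameter near $D$, is a nonzero solution at every point of $\gamma_j$. Thus the point of $D(s,t)$ gives an eigenvalue in $\la(S_j)$. By (D) and (C), these are all the eigenvalues, and they are simple. Hence $u\in\cU$. Its slit function equals $\la$ near $+\infty$, and so everywhere. Its divisor is $D(0,t)$.

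For the estimate, let $V(k)$ be the branch of $\log(\psi(s,t,k)/\psi(0,t,k))-sk$ given by $\int_0^s(\psi'/\psi-k)\,dx$. It is analytic in $K$, and $V=-\frac2{3k}\int_0^sr\,dx+O(k^{-2})$ by Lemma~\ref{Lhe}. On $\gamma_j$ the ratio of the two solutions is real and has at most one zero and one pole. So $\Im V$ takes there at most two values, which differ by $\pi$, and $V$ has only logarithmic singularities. Cauchy's theorem gives
$$
\Big|\int_0^sr\,dx\Big|=\frac3{2\pi}\Big|\sum_j\Im\oint_{\gamma_j}V\,dk\Big|\le\frac32\sum_j|S_j|=:b .
$$
Integration by parts gives $\|r\|^2\le b\|r'\|$ and $|\langle r^3\rangle|\le2b\|r\|\|r'\|$, where $\|\cdot\|$ is the $L^2$ norm. Now \eqref{trace} yields
$$
\tfrac12\|q\|^2+\tfrac16\|r'\|^2\le6\int\xi\eta\,d\nu+\tfrac43|a|b\|r'\|+b^{3/2}\|r'\|^{3/2}.
$$
By Lemma~\ref{Lstr}~iii), $b$ and the integral are bounded in the required way.
\end{proof}

\subsection{Weak limits}

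\begin{lemma}\label{Lweak}
Let $u^m\in\cU$ converge weakly in $\gH$ to $u$, and let their equilibria converge to an equilibrium $\nu$. Then $u\in\cU$, and its equilibrium is $\nu$. For each $j$ with $I_j>0$, the coordinate \eqref{theta} of the divisor point of $u^m$ on $\gamma_j^m$ converges to that of $u$.
\end{lemma}

\begin{proof}
The solutions of $Ly=\la y$ with given Cauchy data $(y,y',y''+py)$ converge locally uniformly in $(x,\la)$. So $\Delta^m(\cdot,s)\to\Delta(\cdot,s)$ locally uniformly. The function $\Delta^m(\cdot,s)$ has one zero in each set $\la^m(S_j^m)$ and no other zeros. These sets converge to the disjoint real sets $\la(S_j)$. By Lemma~\ref{Lhe}, a fixed disc meets them only for $j$ in a finite set independent of $m$. Hurwitz's theorem gives $u\in\cU$. By Lemma~\ref{Lhe} again, the slit function of $u$ equals $\lim\la^m=\la$ for large real $k$. So the equilibrium of $u$ is $\nu$.

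Let $P\in\gamma_j$ be a limit point of the divisor points. A limit of normalized Floquet solutions gives a nonzero Floquet solution with the data $(\la(P),\tau(P))$ that vanishes at $x=0$. By Lemmas~\ref{Lloc}~ii) and~\ref{Lconf}, the value $\la(P)$ is not a fixed eigenvalue. So this solution is a multiple of $\psi(\cdot,P)$, and $P$ is the divisor point of $u$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}~ii)}
{\it Uniqueness.} Let $u,\hat u\in\cU$ have the same equilibrium and the same divisor. For fixed $x$ consider
$$
g(P)=\frac{\psi(x,P)\,\hat\psi(0,P)}{\psi(0,P)\,\hat\psi(x,P)}.
$$
Its poles can only be zeros of $\hat\psi(x,\cdot)$, and there is one simple zero on each oval. By Lemma~\ref{Lhe}, $g\to1$ on $\pa\Pi_N$. Lemma~\ref{Lrig} gives $g=1$. So $L$ and $\hat L$ have the same Floquet solutions, and $u=\hat u$.

{\it Existence.} Let $I^m$ be obtained from $I$ by setting $I_j=0$ for $|j|>m$. By Theorem~\ref{T2}, the parameters $(a,I^m)$ have equilibria $\nu^m$ for large $m$, and $\nu^m\to\nu$. On the ovals of $\nu^m$ take the points with the prescribed coordinates \eqref{theta}. Lemma~\ref{Lfg}, with $t=0$, gives a bounded sequence $u^m\in\cU$. By Lemma~\ref{Lweak}, any weak limit point has the required data. \qed

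\smallskip
By uniqueness, every $u\in\cU$ is such a weak limit. So {\it the bound of Lemma~\ref{Lfg} holds on all of $\cU$}.

\section{Action-angle variables}

\subsection{A boundary problem}
Fix an equilibrium. Let $\cX$ be the Banach space of sequences $\chi=(\chi_j)_{j\in\Z_0}$ of real bounded measurable functions of $\vt\in\R/2\pi\Z$, each taken modulo constants, with the norm $\sup_j\osc\chi_j$. We regard $\chi_j$ as a function on $\gamma_j$ by \eqref{theta}, and we denote its mean in $\vt$ by $[\chi_j]$.

Let $\cK_j\chi_j$ be the Schwarz integral for the exterior of $S_j$. It is analytic outside $S_j$, it vanishes at infinity, and its imaginary part has the boundary values $\chi_j-[\chi_j]$. The Joukowski map gives
\begin{equation}\label{Sch}
|\cK_j\chi_j(k)|\le C\osc\chi_j\,\frac{|S_j|}{\dist(k,S_j)}.
\end{equation}
If $S_j$ is a point, put $\cK_j=0$. For $\sigma\in\cX$ define
$$
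V(k)=\sum_j\Big(\cK_j\sigma_j(k)+\overline{\cK_j\sigma_j(\bar k)}\Big),\qquad
(\cB\sigma)_j=\Im(V-\cK_j\sigma_j)\big|_{\gamma_j}.
$$
By \eqref{loc} we have $\sum|S_j|<\infty$. So the series converges, and $V\to0$ on $\pa\Pi_N$.

\begin{lemma}\label{Lbp}
i) The operator $1+\cB$ is invertible on $\cX$. Consequently, for bounded functions $\chi_j$ with $\sup_j\osc\chi_j<\infty$, the function $V_\chi$ associated with $\sigma=(1+\cB)^{-1}\chi$ satisfies
$$
\Im V_\chi=\chi_j-c_j(\chi)\quad\text{on }\gamma_j,\qquad c_j(\chi)=[\chi_j]-[(\cB\sigma)_j].
$$
It is the only function analytic in $K$, symmetric under conjugation, tending to zero on $\pa\Pi_N$, and having imaginary part bounded near each slit and equal to $\chi_j$ plus a constant on it.

ii) Let $\nu^m\to\nu$, let $\chi^m$ be bounded in $\cX$, and let $\chi_j^m\to\chi_j$ in $L^1$ whenever $I_j>0$. Then $c_j(\chi^m)-[\chi_j^m]\to c_j(\chi)-[\chi_j]$ for every $j$.
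\end{lemma}

\begin{proof}
i) The segments are at a uniformly positive distance from each other. By \eqref{Sch} and Cauchy's estimate, $|\pa_\vt(\cB\sigma)_j|\le C|S_j|\,\|\sigma\|$. Hence $\cB$ is compact.

Let $V$ be as in the uniqueness statement, with all $\chi_j=0$. By reflection, $V$ is continuous up to the slits, and it maps each of them into a horizontal line. By the argument principle, $V$ omits all nonzero values off these countably many lines. So $V=0$. This proves uniqueness. If $\sigma+\cB\sigma=0$, then the associated $V$ vanishes. Thus each $\cK_j\sigma_j$ is entire and hence zero, and $\sigma=0$. The Fredholm alternative proves i).

ii) The ends of the segments converge, and the series $\sum|S_j^m|$ converge uniformly. By \eqref{Sch}, $\cB^m\to\cB$ in norm and $\cB^m\chi^m\to\cB\chi$ in $\cX$. The indices with $I_j=0$ do not contribute in the limit, since $|S_j^m|\to0$ for them. Now $\sigma^m-\chi^m=-(1+\cB^m)^{-1}\cB^m\chi^m$ converges in $\cX$. By \eqref{Sch} again, the means $[(\cB^m\sigma^m)_j]$ converge.
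\end{proof}

Let $D$ be a divisor whose point on $\gamma_j$ has the coordinate $\vt_j\in[0,2\pi]$. Let $\chi_j^D$ be $\pi$ times the indicator function of $[0,\vt_j]$, and let $\chi_j^D=0$ if $I_j=0$. Define the \emph{angles} and the \emph{frequencies} by
$$
\varphi_j=2c_j(\chi^D)\in\R/2\pi\Z\quad(I_j>0),\qquad \omega_j(a,I)=c_j(4\xi\eta).
$$
The two choices $\vt_j=0$ and $\vt_j=2\pi$ give the same angles. The oscillation of $4\xi\eta$ on $S_j$ is $4\pi|j||S_j|$, which is bounded by \eqref{loc}. By Lemma~\ref{Lbp}~ii), the angles and the frequencies are continuous functions of the data. For $I=0$ we get $\omega_j=4\pi j\sqrt{b_{|j|}}$, the frequencies of \eqref{gbe} linearized at $(a,0)$. Finally, define
$$
\Phi(u)=(a,\zeta),\qquad \zeta_j=\sqrt{I_j}\,e^{i\varphi_j},
$$
with $\zeta_j=0$ if $I_j=0$.

\begin{lemma}\label{Lang}
i) For a fixed equilibrium, the angles determine the divisor. If there are finitely many slits, all values of the angles occur.

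ii) For the solutions of Lemma~\ref{Lfg} we have $\varphi_j(t)=\varphi_j(0)-\omega_jt$.
\end{lemma}

\begin{proof}
i) Let $D$ and $\hat D$ have the same angles, and put $V=V_{\chi^{\hat D}}-V_{\chi^D}$. Then $\Im V\in\pi\Z$ on every $\gamma_j$. It jumps by $\pi$ at the point of $D$ and by $-\pi$ at the point of $\hat D$, if these points differ. So $g=e^V$ extends by reflection to a real meromorphic function on $\hat K$ with the divisor $D-\hat D$. Lemma~\ref{Lrig} gives $g=1$, and hence $D=\hat D$. For finitely many slits, $D\mapsto(\varphi_j)$ is a continuous injection between tori of the same dimension. It is onto by invariance of domain.

ii) The function $\psi(0,t,\cdot)$ is real on the ovals and has the divisor $D(0,t)-D$. So $V=\log\psi(0,t,k)-tk^2$ has a single-valued branch in $K$ that vanishes at infinity. On $\gamma_j$ it satisfies
$$
\Im V=\chi_j+\pi m_j,\qquad \chi=\chi^{D}-\chi^{D(0,t)}-2t\xi\eta,\qquad m_j\in\Z .
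$$
By Lemma~\ref{Lbp}~i), $V=V_\chi$ and $c_j(\chi)\in\pi\Z$. This is the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{T3}}
By Theorems~\ref{T1} and~\ref{T2} and Lemma~\ref{Lang}~i), the map $\Phi$ is injective and takes values in the stated set. Its image contains every point of this set with finitely supported $\zeta$.

{\it Surjectivity and continuity of $\Phi^{-1}$.} Let $\Phi(u^m)=(a^m,\zeta^m)\to(a,\zeta)$ in $\R\times\ell_1^2$, where $a<a_*(|\zeta|^2)$. Then the equilibria converge, and $u^m$ is bounded by the last statement of Section~5. By Lemmas~\ref{Lweak} and~\ref{Lbp}~ii), every weak limit point $u$ lies in $\cU$ and satisfies $\Phi(u)=(a,\zeta)$. Taking for $\zeta^m$ the truncations of $\zeta$ proves surjectivity. In general, injectivity shows that $u^m\to u$ weakly, and \eqref{trace} gives $H(u^m)\to H(u)$. The cubic term of $H$ is weakly continuous. So $\frac12\|q^m\|^2+\frac16\|(p^m)'\|^2$ converges to the corresponding quantity for $u$, and $u^m\to u$ in $\gH$.

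{\it Continuity of $\Phi$.} Let $u^m\to u$ in $\cU$. By Lemma~\ref{Lhe}, there is $N$ independent of $m$ with the following two properties. For $|j|>N$, the segment $S_j^m$ lies in the unit disc about $k_j^o$. For $|j|\le N$, it lies inside $C_N$, where $|\la^m|\le z_N^3$. So the measures $\nu_j^m$, $|j|\le N$, have uniformly bounded supports and densities. Then \eqref{trace} shows that $\sum j^2I_j^m$ is bounded.

Along a subsequence, each $\nu_j^m$ converges weakly to some $\nu_j'$. The measures $\nu_n'$ and $\nu_{-n}'$ are mutually singular, because the supports are ordered and the densities on the first $N$ levels are bounded. By Lemma~\ref{Lhe}, the function \eqref{lam} of $\nu'$ equals that of $u$ for large real $k$. Hence $\nu'_j=\nu_j$ for all $j$, and so $\nu^m\to\nu$. Lemmas~\ref{Lweak} and~\ref{Lbp}~ii) give $\zeta_j^m\to\zeta_j$ for each $j$.

In \eqref{trace}, both the whole integral and its part over each $S_j$ converge. For $|j|>N$ these parts are comparable to $j^2I_j^m$. So the tails of the series $\sum j^2I^m_j$ are uniformly small, and $\zeta^m\to\zeta$ in $\ell^2_1$.

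{\it The flow.} The formula \eqref{flow} defines a flow on $\cU$. It is jointly continuous in $(t,u)$, since $\Phi$ is a homeomorphism and each $\omega_j$ is continuous. For finitely supported $\zeta$, its trajectories solve \eqref{gbe} by Lemma~\ref{Lang}~ii). Such data are dense. Passing to the limit in Duhamel's formula, we see that all its trajectories solve \eqref{gbe}. Uniqueness of solutions completes the proof. \qed

\medskip
\noindent{\bf Proof of Corollary~\ref{Cor}.} To contract the range of $\Phi$, first lower $a$ to $\min\{a,-CE\}$, with $C$ from \eqref{astar}. Then replace $\zeta$ by $t\zeta$, with $t$ going from $1$ to $0$. What remains is a half-line. Truncation of $\zeta$ gives the density statement. The set of $\zeta$ with prescribed $|\zeta|^2\in\cI$ is a compact torus in $\ell_1^2$. The motion \eqref{flow} on it is a uniform limit of quasi-periodic motions, and $\Phi^{-1}$ is uniformly continuous on it. \qed

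\end{document}
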